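\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\proj}{\mathbf{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\nn}{\mathfrak{n}}
\DeclareMathOperator{\num}{num}

\begin{document}

\title[Iterated two-cover descent and effective Mordell]{Iterated two-cover descent and effective Mordell for hyperelliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
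From a rational point on a hyperelliptic curve over a number field, we construct elliptic curves whose discriminants are $8$th, $16$th, $32$nd, \dots\ powers away from a fixed set of primes, over fields unramified away from that set. We deduce that an effective Szpiro inequality over number fields, with the exponent $6+\eps$ replaced by any constant, gives an algorithm for the rational points of all hyperelliptic curves. If its error term is linear in the logarithmic discriminant, it also gives Stoll's conjecture that points on genus 2 curves have height polynomial in the coefficients. We also prove a converse to a theorem of Moret-Bailly: the weak $abc$ conjecture over number fields is equivalent to a linear height bound in Mordell's conjecture for hyperelliptic curves.
\end{abstract}

\maketitle

\section{Introduction}
\label{section:intro}

Let $C$ be a smooth projective curve of genus $g \geq 2$ over a number field $k$. Faltings \cite{Faltings} proved that $C(k)$ is finite, but no algorithm is known to list its elements, even for $g = 2$ and $k = \QQ$. Descent and Chabauty's method settle many examples; Hast \cite{Hast} records how often two-cover descent succeeds on a large set of genus $2$ curves, and the ways in which it fails. There are algorithms for certain curves mapping to Hilbert modular varieties \cite{Alpoge}, and for all curves under the Hodge, Tate and Fontaine--Mazur conjectures \cite{AL}.

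Another route is to derive a height bound from Szpiro's conjecture \cite{Szpiro} or from the $abc$ conjecture. Elkies \cite{Elkies} did this using a Belyi map of $C$. If the map has degree $D$, his argument needs the $abc$ inequality with an exponent below $D/(D + 2 - 2g)$. Treating all genus $2$ curves in this way therefore takes the sharp exponent $1+\eps$. Recent work on polynomial $abc$ \cite{Orbifold} likewise restricts the exponent in terms of the curve. In the other direction, Moret-Bailly \cite{MB} showed that a height bound for the algebraic points of one genus $2$ curve, linear in the logarithmic discriminant, implies the \emph{weak} $abc$ conjecture, that is, the $abc$ inequality with some exponent. These two implications do not meet.

In this paper we close the gap for hyperelliptic curves by showing that any exponent will do. The main results are as follows.
\begin{enumerate}
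  \item Suppose Szpiro's inequality holds over number fields with a computable error term, and with an exponent that is constant or merely $o(d^{1/5})$ in the degree $d$. Then there is an algorithm computing the rational points of every hyperelliptic curve over every number field (Theorem \ref{thm:szpiro}).
  \item If the error term is linear in the logarithmic discriminant, then rational points on $y^2 = f(x)$ have height polynomial in the coefficients of $f$. In genus $2$ this is a conjecture of Stoll \cite[Conj.~3]{Stoll}; Granville \cite{Granville} had derived the case of quadratic twists of a fixed curve from the sharp $abc$ conjecture. Weak forms of the conjectures of Frey and Hall also follow (Corollary \ref{cor:Q}).
  \item The weak $abc$ conjecture over number fields is equivalent to a linear height bound for all hyperelliptic curves (Theorem \ref{thm:equivalence}). For an algorithm, an exponentially weaker inequality is enough (Theorem \ref{thm:exponential}).
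\end{enumerate}
We do not obtain an unconditional algorithm. The construction behind these implications (Theorem \ref{thm:tower}) is unconditional, but their hypotheses are open.

The geometric idea is due to Bogomolov and Tschinkel \cite{BT02}. Using translations on elliptic curves, they proved that every hyperelliptic curve has an \'etale cover dominating a fixed genus $2$ curve, and they noted that Mordell's conjecture transfers along such covers. In \cite{BT05} they raised ramification indices by related constructions, and the existence of covers like ours, without estimates, can be extracted from their work. Poonen \cite{Poonen} enlarged the class of curves, and Ellenberg and Hast \cite{EH} applied the result to non-abelian Chabauty. Our contribution is a recursion, with estimates uniform in the curve and in the number of steps, together with the applications above. We also use Siegel's observation \cite{Siegel} that differences of the square roots below are units at integral points.

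To describe the construction, let $C\colon y^2 = (x - e_1)\cdots(x - e_5)$ and put $s_i = \sqrt{x - e_i}$. The ratios $s_i/s_j$ generate the function field of a genus $5$ curve $Z$, which is geometrically the curve used for two-cover descent in \cite{Hast}. Together with $y$ they generate that of the genus $17$ \'etale cover $W \to C$. In place of mapping $Z$ to an elliptic curve, we take the cross-ratio $u$ of $s_1, s_2, s_3, s_4$. On $W$, this function takes the values $0, 1, \infty$ only with multiplicity $4$. Two further square roots produce a new configuration of five points to which the same formula applies, and each repetition doubles the multiplicity. After enough steps the conductor of $u$ is an arbitrarily small fraction of its height, and the size of the exponent no longer matters.

In section \ref{section:cross-ratio} we estimate the cross-ratio at each place. In section \ref{section:tower} we iterate the construction. In section \ref{section:elliptic} we pass to elliptic curves and deal with the archimedean places, which Szpiro's inequality does not see. Section \ref{section:results} contains the main theorems, and section \ref{section:examples} gives examples.

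\section{Cross-ratios on genus 5 curves}
\label{section:cross-ratio}

Let $L$ be a number field. For a place $w$ of $L$, let $|\cdot|_w$ extend the usual absolute value of $\QQ$, and put $n_w = [L_w : \QQ_w]/[L : \QQ]$. If $w$ is finite, we also write $w$ for the valuation with image $\mathbb{Z}$, put $w^+ = \max(w, 0)$, and let $Nw$ be the size of the residue field. For $a \in L^*$, define
\[
h(a) = \sum_{w} n_w \log^+ |a|_w^{-1}, \qquad
\num(a) = \sum_{w \text{ finite}} n_w \log^+ |a|_w^{-1}.
\]
The first is the absolute logarithmic height, and the second measures the numerator of $a$. Neither depends on $L$. Throughout, $\mu$ denotes either $h$ or $\num$. In both cases $\mu(ab) \leq \mu(a) + \mu(b)$ and $\mu(\pm a^m) = m\mu(a)$ for $m \geq 1$. The height of a tuple $(a_1, \dots, a_m)$, or of a polynomial with these coefficients, is that of the point $(1 : a_1 : \dots : a_m)$. We use the standard properties of heights \cite[Ch.~1--2]{BG} freely.

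In sections \ref{section:cross-ratio}--\ref{section:elliptic}, implied constants are effectively computable and depend only on the indicated subscripts.

\begin{definition}
\label{def:u}
Let $x, e_1, e_2, e_3, e_4$ be distinct algebraic numbers. Given square roots $s_i$ of $x - e_i$, put
\begin{equation}
\label{eqn:u}
u = \frac{(s_1 - s_2)(s_3 - s_4)}{(s_1 - s_3)(s_2 - s_4)}, \qquad \text{so that} \qquad
1 - u = \frac{(s_1 - s_4)(s_2 - s_3)}{(s_1 - s_3)(s_2 - s_4)}.
\end{equation}
Let $U$ be the list of eight values of $u$ given by the choices of square roots up to a common sign.
\end{definition}

We have
\begin{equation}
\label{eqn:siegel}
(s_i - s_j)(s_i + s_j) = e_j - e_i,
\end{equation}
so no factor in \eqref{eqn:u} vanishes, and $u \neq 0, 1$.

\begin{proposition}
\label{prop:local}
Let $|\cdot|$ be a non-archimedean absolute value on $\overline{\QQ}$ such that $|2| = 1$, $|e_i| \leq 1$, and $|e_i - e_j| = 1$ for $i \neq j$. Put $X = \max(1, |x|)$. For every $u \in U$, both $|u|$ and $|1 - u|$ lie in $\{1, X^2, X^{-2}\}$.
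\end{proposition}

\begin{proof}
If $X = 1$, then both factors on the left of \eqref{eqn:siegel} are integral, hence units. Thus $|u| = |1 - u| = 1$.

Suppose $X > 1$. Then $|s_i| = X^{1/2}$, and $s_i/s_1$ reduces to a sign $\eps_i = \pm 1$ in the residue field. If $\eps_i \neq \eps_j$, then $|s_i - s_j| = X^{1/2}$. If $\eps_i = \eps_j$, then $|s_i + s_j| = X^{1/2}$, so $|s_i - s_j| = X^{-1/2}$ by \eqref{eqn:siegel}. Consider the three products $(s_i - s_j)(s_k - s_l)$ occurring in \eqref{eqn:u}. If all four signs agree, each product has absolute value $X^{-1}$. If exactly three agree, each has absolute value $1$. If the signs split into two pairs, one product has absolute value $X^{-1}$ and the other two have absolute value $X$. Taking ratios gives the result.
\end{proof}

\begin{proposition}
\label{prop:height}
Let $x \neq 0$ and $e = (e_1, \dots, e_4)$. Then
\[
\mu(1/x) \leq 4 \max_{u \in U} \mu(1 - u) + h(e) + \log 16,
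\]
and $h(u) \leq h(x) + h(e) + \log 8$ for every $u \in U$.
\end{proposition}

\begin{proof}
Work in a number field containing $x$, the $s_i$ and a square root $\sigma$ of $x$, and fix a place $w$. Put $A = \max(1, |e_1|_w, \dots, |e_4|_w)$. Put $\gamma = |4|_w^{-1}$ if $w$ is finite and $\gamma = 4$ otherwise. We claim that
\begin{equation}
\label{eqn:local-height}
\log^+ |x|_w \leq \log(\gamma A) + \frac{1}{2} \sum_{u \in U} \log^+ |1 - u|_w^{-1}.
\end{equation}
This is clear if $|x|_w \leq \gamma A$, so assume $|x|_w > \gamma A$.

Let $\tau_i$ be a square root of $x - e_i$ with $|\tau_i - \sigma|_w \leq |\tau_i + \sigma|_w$. The product of these two quantities is $|e_i|_w$, so $|\tau_i - \sigma|_w \leq A^{1/2}$. It follows that $|\tau_i + \tau_j|_w = |2\sigma|_w$ if $w$ is finite, and $|\tau_i + \tau_j|_w \geq |\sigma|_w$ otherwise. For the choice $(s_1, s_2, s_3, s_4) = (\tau_1, -\tau_2, -\tau_3, \tau_4)$, equations \eqref{eqn:u} and \eqref{eqn:siegel} give
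\[
|1 - u|_w = \left| \frac{(e_1 - e_4)(e_2 - e_3)}{(\tau_1 + \tau_4)(\tau_2 + \tau_3)(\tau_1 + \tau_3)(\tau_2 + \tau_4)} \right|_w \leq \left( \frac{\gamma A}{|x|_w} \right)^2.
\]
This proves \eqref{eqn:local-height}. Multiply it by $n_w$ and sum over all places, or over the finite places. The terms $\log(\gamma A)$ are nonnegative, and their sum over all places is $h(e) + \log 16$. This gives the first inequality.

For the second, $u$ is a ratio of quadratic forms in the $s_i$, each with four terms. Hence
\[
h(u) \leq h(x - e_1 : \dots : x - e_4) + \log 4 \leq h(x) + h(e) + \log 8. \qedhere
\]
\end{proof}

\begin{remark}
The proof of Proposition \ref{prop:local} also applies to the places of the function field of the curve $W$ from the introduction. There $x$ has double poles, which explains the multiplicity $4$. Only the multiplicity over $x = \infty$ is doubled. The points $e_i$ need even multiplicity only to keep the square roots unramified.
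\end{remark}

\section{Iterating the descent}
\label{section:tower}

For a number field $L$ and a finite set $S$ of finite places of $L$, put
\[
\delta(L) = \frac{\log |\operatorname{disc} L|}{[L : \QQ]}, \qquad \nu_L(S) = \frac{1}{[L : \QQ]} \sum_{w \in S} \log Nw.
\]
In a finite extension $L'$ we again write $S$ for the set of places above $S$. Then $\nu_{L'}(S) \leq \nu_L(S)$ and $\delta(L) \leq \delta(L')$. ``Unramified outside $S$'' refers to finite places only.

\begin{lemma}
\label{lemma:disc}
If $L'/L$ is unramified outside $S$ and all its ramification indices divide $N$, then $\delta(L') \leq \delta(L) + \nu_L(S) + \log N$.
\end{lemma}

\begin{proof}
At a place $w$ with ramification index $e$, the different has valuation at most $e - 1 + w(e)$ \cite[Thm.~III.2.6]{Neukirch}. So the different divides $N \prod_{v \in S} \mathfrak{p}_v \mathcal{O}_{L'}$. Now take norms.
\end{proof}

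\begin{definition}
An element $u \in L \setminus \{0, 1\}$ is \emph{$M$-divisible outside $S$} if $M$ divides $w(u)$ and $w(1 - u)$ for every finite place $w \notin S$.
\end{definition}

\begin{proposition}
\label{prop:step}
Let $\xi, \alpha_0, \dots, \alpha_4$ be distinct elements of a number field $K$, and put $A = 1 + \max_i h(\alpha_i)$. Let $M$ be a positive even integer, and let $S$ be a finite set of finite places containing those above $2$. Suppose that for every finite $v \notin S$,
\[
v(\alpha_i - \alpha_j) = 0 \quad (i \neq j), \qquad 2 \mid v^+(\xi - \alpha_i) \quad (1 \leq i \leq 4), \qquad M \mid v^+(\xi - \alpha_0).
\]
Then there are an extension $K'/K$, generated by three square roots and unramified outside $S$, and an element $u \in K' \setminus \{0, 1\}$ that is $2M$-divisible outside $S$, such that
\[
\mu(\xi - \alpha_0) \leq 4\mu(1 - u) + O(A), \qquad h(u) \leq h(\xi) + O(A).
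\]
\end{proposition}

\begin{proof}
Put $x = 1/(\xi - \alpha_0)$ and $e_i = 1/(\alpha_i - \alpha_0)$. Outside $S$, the $e_i$ and their differences are units. Let $K' = K(s_2/s_1, s_3/s_1, s_4/s_1)$; this field contains $U$. We have
\[
\left( \frac{s_i}{s_1} \right)^2 = \frac{e_i (\xi - \alpha_i)}{e_1 (\xi - \alpha_1)}.
\]
For $v \notin S$, the valuations $v(\xi - \alpha_i)$ are either all nonnegative, and hence even, or all negative and equal. In both cases the right side has even valuation, so $K'/K$ is unramified at $v$.

For $w$ above $v$, Proposition \ref{prop:local} shows that $w(u)$ and $w(1 - u)$ lie in $\{0, \pm 2v^+(\xi - \alpha_0)\}$. So every $u \in U$ is $2M$-divisible outside $S$. Choose one maximizing $\mu(1 - u)$ and apply Proposition \ref{prop:height}.
\end{proof}

\begin{theorem}
\label{thm:tower}
Let $k$ be a number field, let $f \in k[x]$ be squarefree of degree $n \geq 5$, and let $\alpha \in \overline{k}$ be a root of $f$. Let $\xi \in k$ be such that $f(\xi)$ is a nonzero square in $k$. Put
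\[
B = h(f) + \delta(k) + 1,
\]
and fix $\mu \in \{h, \num\}$. There is a finite set $S$ of finite places of $k$, depending only on $f$ and containing the places above $2$, with $\nu_k(S) = O_n(B)$. For all $m \geq 0$ there are extensions $L_m/k$ containing the roots of $f$, and elements $u_m \in L_m \setminus \{0, 1\}$, such that:
\begin{enumerate}
  \item $L_m/k$ is unramified outside $S$, has degree at most $2^{5m+4}\, n!$, and satisfies $\delta(L_m) \leq 5m \log 2 + O_n(B)$;
  \item $u_m$ is $2^{m+2}$-divisible outside $S$;
  \item $\mu(1 - u_m) \leq 16 \mu(1 - u_{m+1}) + O(1)$ and $h(u_{m+1}) \leq \frac{1}{4} h(u_m) + O(1)$;
  \item $\mu(\xi - \alpha) \leq 4 \cdot 16^m \bigl( \mu(1 - u_m) + O(1) \bigr) + O_n(B)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $S$ consist of the places above $2$, the places at which some coefficient of $f$ is not integral, and those at which the leading coefficient or the discriminant of $f$ is not a unit. Then $\nu_k(S) = O_n(B)$. Let $K$ be generated over $k$ by $\sqrt{2}$ and the roots of $f$. It is Galois of degree dividing $2 \cdot n!$ and is unramified outside $S$. The roots of $f$ have height $O(B)$.

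Let $v \notin S$ be a finite place of $K$. The roots of $f$ are integral at $v$ and have distinct reductions. If $v(\xi) < 0$, then $v^+(\xi - \alpha') = 0$ for every root $\alpha'$. If $v(\xi) \geq 0$, then at most one $\xi - \alpha'$ is not a unit, and its valuation is $v(f(\xi))$, which is even. So Proposition \ref{prop:step} applies with $M = 2$, with $\alpha_0 = \alpha$, and with any four other roots. It gives $L_0$ and $u_0$ satisfying (2) and
\begin{equation}
\label{eqn:start}
\mu(\xi - \alpha) \leq 4\mu(1 - u_0) + O(B).
\end{equation}

Suppose $L_m$ and $u = u_m$ have been constructed, and put $M = 2^{m+2}$. Consider the equation
\begin{equation}
\label{eqn:T}
u = (T - 1)^2 (T + 1)^2, \qquad \text{equivalently} \qquad 1 - u = T^2 (\sqrt{2} - T)(\sqrt{2} + T).
\end{equation}
The product of $\sqrt{2} - T$ over its four roots $T$ is $1 - u$. We may therefore choose a root with
\begin{equation}
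\label{eqn:choice}
\mu(1 - u) \leq 4\mu(T - \sqrt{2}).
\end{equation}
Put $y = T^2 - 1$, so that $y^2 = u$ and $T^2 = 1 + y$. Then $h(T) \leq \frac{1}{4} h(u) + O(1)$.

We check that $L_m(T)/L_m$ is unramified outside $S$. For $L_m(y)/L_m$ this holds because $u$ has even valuations there. Let $w \notin S$ be a finite place of $L_m(y)$. If $w(u) < 0$, then $w(1 + y) = w(u)/2$, which is even since $4 \mid M$. If $w(u) \geq 0$, then at most one of $1 \pm y$ is not a unit, so $w(1 + y)$ equals $0$ or $w(1 - u)$ and is again even. Thus adjoining $T$ is unramified at $w$.

Now take
\[
(\alpha_0, \dots, \alpha_4) = (\sqrt{2}, -\sqrt{2}, 0, 1, -1).
\]
These numbers differ from $T$ because $u \neq 0, 1$, and their differences are units away from $2$. Let $v \notin S$ be a finite place of $L_m(T)$ with $v(T - \alpha_i) > 0$. The other four numbers $T - \alpha_j$ are then units, so \eqref{eqn:T} gives
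\[
v(T - \alpha_i) =
\begin{cases}
  v(1 - u) & \text{if } \alpha_i = \pm\sqrt{2}, \\
  v(1 - u)/2 & \text{if } \alpha_i = 0, \\
  v(u)/2 & \text{if } \alpha_i = \pm 1.
\end{cases}
\]
All of these are even, and the first is divisible by $M$. Proposition \ref{prop:step}, applied to $T \in L_m(T)$, gives $L_{m+1}$ and an element $u_{m+1}$ that is $2M$-divisible outside $S$. Its two inequalities, with \eqref{eqn:choice} and the bound on $h(T)$, give (3).

The extension $L_m/K$ is a tower of at most $5m + 3$ quadratic extensions. So the degree and the ramification indices of $L_m/k$ divide $2^{5m+4}\, n!$, and (1) follows from Lemma \ref{lemma:disc}. Finally, (4) follows from \eqref{eqn:start} and (3) by induction.
\end{proof}

\section{Passing to elliptic curves}
\label{section:elliptic}

For an elliptic curve $E/L$, let $\dd(E)$ and $\nn(E)$ be the logarithms of the norms of its minimal discriminant and its conductor, each divided by $[L : \QQ]$. For $u \in L \setminus \{0, 1\}$, let $R(u)$ be the set of finite places at which $u$ or $1 - u$ is not a unit, and put
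\[
r_L(u) = \nu_L(R(u)), \qquad z(u) = \num(u) + \num(1 - u) + \num(1/u).
\]
Then $r_L(u) \leq z(u) \leq 3h(u) + \log 2$. If $u$ is $M$-divisible outside $S$, then
\begin{equation}
\label{eqn:radical}
r_L(u) \leq \nu_L(S) + \frac{z(u)}{M} \leq \nu_L(S) + \frac{3h(u) + \log 2}{M}.
\end{equation}
Let $E_u$ be the Legendre curve $Y^2 = X(X - 1)(X - u)$.

\begin{lemma}
\label{lemma:legendre}
Every elliptic curve $E/L$ with $j(E) = j(E_u)$ satisfies $2z(u) \leq \dd(E) + \log 256$. If $M$ is even, $S$ contains the places above $2$, and $u$ is $M$-divisible outside $S$, then
\[
\nn(E_u) \leq \frac{\dd(E_u)}{2M} + 2\nu_L(S) + \log 1728.
\]
\end{lemma}

\begin{proof}
At a finite place $w$, at most one of $w^+(u)$, $w^+(1 - u)$, $w^+(1/u)$ is nonzero. Let $a_w$ be their sum. If $a_w > 0$, the formula
\[
j = 256 \frac{(u^2 - u + 1)^3}{u^2 (1 - u)^2}
\]
gives $w(j) = w(256) - 2a_w$. The minimal discriminant has valuation at least $-w(j)$, which proves the first claim.

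Let $w \notin S$. If $a_w = 0$, then $E_u$ has good reduction. If $a_w > 0$, it has multiplicative reduction. This is clear when $u$ is integral. Otherwise, as $a_w$ is even, $E_u$ has the model $Y^2 = X(X - \pi^{a_w})(X - \pi^{a_w} u)$ for a uniformizer $\pi$, and this model has nodal reduction. So at such a place the conductor has exponent $1$ and the minimal discriminant has exponent $2a_w \geq 2M$. At $w \in S$, the conductor has exponent at most $2 + 3w(3) + 6w(2)$ \cite[Thm.~IV.10.4]{Silverman}. Summing over $w$ proves the second claim.
\end{proof}

\begin{definition}
\label{def:szpiro}
A \emph{weak Szpiro bound} consists of a nondecreasing function $\kappa\colon \NN \to [1, \infty)$ with $\kappa(d) = o(d^{1/5})$, and a function $\Psi\colon \NN \times [0, \infty) \to [1, \infty)$ that is nondecreasing in each variable, such that
\begin{equation}
\label{eqn:szpiro}
\dd(E) \leq \kappa(d)\, \nn(E) + \Psi(d, \delta(L))
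\end{equation}
for every number field $L$ of degree $d$ and every elliptic curve $E/L$. The bound is \emph{computable} if $\kappa$ and $\Psi$ take computable integer values at integer arguments. It is \emph{linear} if $\Psi(d, \delta) = \lambda(d)(\delta + 1)$ for some function $\lambda$.
\end{definition}

Szpiro's conjecture asserts that $\kappa$ can be taken to be any constant greater than $6$.

For the rest of this section, assume that a weak Szpiro bound is given. Call a function $[1, \infty) \to [1, \infty)$ \emph{admissible} if it is built by finitely many sums and compositions from the functions $B \mapsto cB$ and $B \mapsto \Psi(d, B)$, where $c, d \in \NN$. Admissible functions are nondecreasing, and they are $O(B)$ if the Szpiro bound is linear.

\begin{proposition}
\label{prop:numerators}
For all $n \geq 5$ and $d \geq 1$ there is an admissible function $\Phi$ such that, in the situation of Theorem \ref{thm:tower} with $[k : \QQ] \leq d$, we have $\num(\xi - \alpha) \leq \Phi(B)$.
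\end{proposition}

\begin{proof}
Since $\kappa(D) = o(D^{1/5})$, there is a least $m$ such that $D = 2^{5m+4}\, n!\, d$ and $M = 2^{m+2}$ satisfy $\kappa(D) \leq M$. Apply Theorem \ref{thm:tower} with $\mu = \num$, and let $E = E_{u_m}$ over $L_m$. By \eqref{eqn:szpiro} and Lemma \ref{lemma:legendre},
\[
\dd(E) \leq \tfrac{1}{2} \dd(E) + M \bigl( 2\nu_k(S) + \log 1728 \bigr) + \Psi\bigl( D,\ 5m \log 2 + O_n(B) \bigr).
\]
So $\dd(E)$ is at most an admissible function of $B$. Now use $\num(1 - u_m) \leq z(u_m) \leq \frac{1}{2}\dd(E) + \log 16$ and Theorem \ref{thm:tower}(4).
\end{proof}

This controls only the finite places. With sharp exponents, the archimedean places can be recovered by Mochizuki's noncritical Belyi maps \cite{Mochizuki}. We use the same pigeonhole principle, that a number of degree $d$ cannot have a conjugate close to each of $d + 1$ separated points. The extra points come from a second use of Proposition \ref{prop:numerators}.

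\begin{proposition}
\label{prop:units}
For every $d \geq 1$ there is an admissible function $\Phi$ such that
\[
h(t) \leq \Phi\bigl( z(t) + \delta(L) + 1 \bigr)
\]
whenever $[L : \QQ] \leq d$ and $t \in L \setminus \{0, 1\}$.
\end{proposition}

\begin{proof}
Write $b(t) = z(t) + \delta(L) + 1$. We first find an admissible $\Phi_1$, depending only on $d$, such that
\begin{equation}
\label{eqn:double}
b(2t) \leq \Phi_1(b(t)) \qquad \text{for } t \in L \setminus \{0, 1, \tfrac{1}{2}\}.
\end{equation}
Let $\xi^5 = 4t(1 - t)$, so that $1 - \xi^5 = (1 - 2t)^2$ is a nonzero square. The extension $k = L(\xi, \zeta_5)$ of $L$ is Galois of degree dividing $20$. It is unramified outside $R(t)$ and the places above $10$, so $\delta(k) = O(b(t))$ by Lemma \ref{lemma:disc}. Proposition \ref{prop:numerators}, for $f = 1 - x^5$ over $k$, bounds each term on the right side of
\[
2\num(1 - 2t) = \num(1 - \xi^5) \leq \sum_{i=0}^{4} \num(\xi - \zeta_5^i)
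\]
by an admissible function of $b(t)$. We also have $\num(2t) \leq \num(t) + \log 2$ and $\num(1/(2t)) \leq \num(1/t)$. This proves \eqref{eqn:double}.

If $2^i t = 1$ for some $0 \leq i \leq d$, then $h(t) \leq d \log 2$. Otherwise, iterating \eqref{eqn:double} bounds all of $b(t), b(2t), \dots, b(2^d t)$ by one admissible function of $b(t)$. The $d + 1$ discs
\[
\{X \in \CC : |1 - 2^i X| < 1/3\}, \qquad 0 \leq i \leq d,
\]
are pairwise disjoint, so one of them contains no conjugate of $t$. For that $i$,
\[
h(1 - 2^i t) \leq \num(1 - 2^i t) + \log 3 \leq b(2^i t) + \log 3.
\]
Since $h(t) \leq h(1 - 2^i t) + (d + 1)\log 2$, the result follows.
\end{proof}

\section{Results}
\label{section:results}

In this section, $k$ is a number field, $f \in k[x]$ is squarefree of degree $n \geq 5$, and $C$ is the smooth projective model of $y^2 = f(x)$. As before, $B = h(f) + \delta(k) + 1$. The height $h(P)$ of a point $P \in C(k)$ is that of $x(P) \in \proj^1(k)$. Weierstrass points and points at infinity have height $O(B)$, so we may ignore them. Theorem \ref{thm:tower} applies to $\xi = x(P)$ for every other point.

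\begin{theorem}
\label{thm:szpiro}
Assume a weak Szpiro bound.
\begin{enumerate}
  \item If it is computable, there is an algorithm that takes $k$ and $f$ as input and returns $C(k)$.
  \item If it is linear, then for all $n$ and $d$ there is a constant $c(n, d)$ such that
  \[
  h(P) \leq c(n, d) \bigl( h(f) + \delta(k) + 1 \bigr)
  \]
  whenever $[k : \QQ] \leq d$ and $P \in C(k)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $K$ be the splitting field of $f$. It has degree at most $n!\, d$, and $\delta(K) = O_n(B)$ by Theorem \ref{thm:tower}(1). Choose three roots $\alpha_0, \alpha_1, \alpha_2$ and put
\[
t = \frac{(\xi - \alpha_0)(\alpha_1 - \alpha_2)}{(\xi - \alpha_2)(\alpha_1 - \alpha_0)}, \qquad \text{so that} \qquad
1 - t = \frac{(\xi - \alpha_1)(\alpha_2 - \alpha_0)}{(\xi - \alpha_2)(\alpha_1 - \alpha_0)}.
\]
Since $(\xi - \alpha_j)/(\xi - \alpha_i) = 1 + (\alpha_i - \alpha_j)/(\xi - \alpha_i)$, the ultrametric inequality gives
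\[
\num\left( \frac{\xi - \alpha_i}{\xi - \alpha_j} \right) \leq \num(\xi - \alpha_i) + h(\alpha_i - \alpha_j).
\]
Hence $z(t) \leq \sum_{i=0}^{2} \num(\xi - \alpha_i) + O(B)$. By Propositions \ref{prop:numerators} and \ref{prop:units}, $h(t)$ is at most an admissible function of $B$ depending only on $n$ and $d$. The same then holds for $h(\xi) \leq h(t) + O(B)$. This proves (2).

If the Szpiro bound is computable, the proofs above construct this admissible function explicitly from $n$ and $d$. We can therefore compute an upper bound for $h(P)$, list the elements $\xi \in k$ up to that height, and test whether $f(\xi)$ is a square. This proves (1).
\end{proof}

\begin{corollary}
\label{cor:Q}
Assume a linear weak Szpiro bound. Then there is a constant $c$ with the following properties.
\begin{enumerate}
  \item \textup{(Stoll's conjecture.)} If $f$ is a squarefree quintic or sextic with integer coefficients of absolute value at most $N$, and $P \in C(\QQ)$, then the numerator and denominator of $x(P)$ are at most $(2N)^c$ in absolute value.
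  \item \textup{(Weak form of Hall's conjecture.)} If $a, b$ are integers with $a^3 \neq b^2$, then $|a| \leq |2(a^3 - b^2)|^c$.
  \item \textup{(Weak form of Frey's height conjecture.)} The minimal equation of an elliptic curve over $\QQ$ of conductor $N$ satisfies $\max(|c_4|^3, |\Delta|) \leq N^c$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) is a case of Theorem \ref{thm:szpiro}(2). For the others, let $E/\QQ$ have an integral Weierstrass equation with invariants $c_4$ and $\Delta$. The field $L = \QQ(E[2])$ is Galois of degree dividing $6$ and is unramified outside $2\Delta$, so $\delta(L) \leq \log|12\Delta|$. It contains a Legendre parameter $t$ of $E$, and $2z(t) \leq \log|256\Delta|$ by Lemma \ref{lemma:legendre}. By Proposition \ref{prop:units}, $h(t)$ is at most a constant multiple of $\log|2\Delta|$, and hence so is $h(j(E))$. Thus $|c_4|^3 = |j(E)\Delta|$ is at most a fixed power of $|2\Delta|$.

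For (2), take $Y^2 = X^3 - 3aX + 2b$, which has $c_4 = 144a$ and $\Delta = 1728(a^3 - b^2)$. For (3), take the minimal equation and bound $\Delta$ by \eqref{eqn:szpiro} over $\QQ$.
\end{proof}

If we start from $abc$, the dependence on the degree disappears and we obtain an equivalence. The implication from (3) to (1) below is Moret-Bailly's argument \cite{MB}.

\begin{theorem}
\label{thm:equivalence}
The following statements are equivalent.
\begin{enumerate}
  \item \textup{(Weak $abc$.)} There is a constant $\kappa$ such that $h(u) \leq \kappa \bigl( r_L(u) + \delta(L) + 1 \bigr)$ for all number fields $L$ and all $u \in L \setminus \{0, 1\}$.
  \item For each $n \geq 5$ there is a constant $c_n$ such that $h(P) \leq c_n \bigl( h(f) + \delta(k) + 1 \bigr)$ for all $k$, all squarefree $f \in k[x]$ of degree $n$, and all $P \in C(k)$.
  \item There are a curve $X$ of genus at least $2$ over a number field $k_0$, a height $h_X$ attached to an ample divisor, and a constant $c$, such that $h_X(P) \leq c(\delta(L) + 1)$ for all finite $L/k_0$ and all $P \in X(L)$.
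\end{enumerate}
The constants $c_n$ are effectively computable from $n$ and $\kappa$.
\end{theorem}

\begin{proof}
Assume (1). Let $m$ be least with $2^{m+2} \geq 6\kappa$, and apply Theorem \ref{thm:tower} with $\mu = h$. By \eqref{eqn:radical},
\[
h(u_m) \leq \tfrac{1}{2} h(u_m) + \kappa \bigl( \nu_k(S) + \delta(L_m) + 2 \bigr).
\]
So $h(u_m) = O_{n, \kappa}(B)$, and Theorem \ref{thm:tower}(4) gives $h(\xi) = O_{n, \kappa}(B)$, with effective constants. This proves (2). Clearly (2) implies (3).

Assume (3). After enlarging $k_0$, Belyi's theorem \cite[§12.3]{BG} gives a map $\beta\colon X \to \proj^1$ over $k_0$ unramified outside $0, 1, \infty$. It extends to a finite \'etale cover of $\proj^1 \setminus \{0, 1, \infty\}$ over $\mathcal{O}_{k_0}[1/N]$, for some $N$ divisible by $\operatorname{disc} k_0$. Let $u \in L \setminus \{0, 1\}$ and $P \in \beta^{-1}(u)$. The field $L' = Lk_0(P)$ has bounded degree over $L$, and is unramified over $L$ outside $R(u)$ and the places above $N$. By Lemma \ref{lemma:disc}, $\delta(L') \leq \delta(L) + r_L(u) + O_\beta(1)$. Since $h(u)$ is bounded by a linear function of $h_X(P)$, statement (1) follows.
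\end{proof}

By letting the number of steps depend on the point, we can start from a much weaker inequality. Over $\QQ$ alone, \eqref{eqn:exponential} holds for every $\theta > 1/3$ by a theorem of Stewart and Yu \cite{SY}.

\begin{theorem}
\label{thm:exponential}
Suppose there are constants $c \geq 1$ and $0 < \theta < 1/10$ such that
\begin{equation}
\label{eqn:exponential}
h(u) \leq c \left( [L : \QQ]\, e^{r_L(u) + \delta(L)} \right)^{\theta}
\end{equation}
for all number fields $L$ and all $u \in L \setminus \{0, 1\}$. Then $h(P) \leq \bigl( [k : \QQ]\, e^{B} \bigr)^{c'}$ for all $P \in C(k)$, where $c'$ is effectively computable from $c$, $\theta$ and $n$. In particular, there is an algorithm computing $C(k)$.
\end{theorem}

\begin{proof}
Apply Theorem \ref{thm:tower} with $\mu = h$. By part (3), the sequence $h(u_m)$ is bounded, so there is a least $m$ with $h(u_m) \leq 2^{m+2}$. If $m \geq 1$, part (3) also gives
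\[
2^{m+1} < h(u_{m-1}) \leq 16 h(u_m) + O(1).
\]
So in all cases $2^m = O(h(u_m) + 1)$.

By \eqref{eqn:radical} and the choice of $m$, we have $r_{L_m}(u_m) \leq \nu_k(S) + 4$. Inserting this and part (1) into \eqref{eqn:exponential} yields
\[
2^m \leq O(c) \left( 2^{10m} [k : \QQ]\, e^{O_n(B)} \right)^{\theta}.
\]
As $10\theta < 1$, this bounds $2^m$ by an effective power of $[k : \QQ]\, e^B$. By part (4), $h(\xi) = O(32^m) + O_n(B)$, and the result follows.
\end{proof}

The conclusions extend to further curves, including all superelliptic and bielliptic ones.

\begin{corollary}
\label{cor:solvable}
Let $X$ be a curve of genus at least $2$ over a number field $k_0$, and let $G$ be a group of geometric automorphisms of $X$. Suppose that $X/G$ has genus $1$ or $2$, or that $X/G$ has genus $0$ and $G$ is solvable. Under the hypothesis of Theorem \ref{thm:szpiro}\textup{(1)} or of Theorem \ref{thm:exponential}, there is an algorithm computing $X(L)$ for every finite extension $L/k_0$. Under weak $abc$, the curve $X$ satisfies the bound in Theorem \ref{thm:equivalence}\textup{(3)}.
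\end{corollary}

\begin{proof}
By Poonen's theorem \cite[Thm.~1.7]{Poonen}, there are a finite \'etale cover $Y \to X$ and a nonconstant map from $Y$ to a hyperelliptic curve $C$, all defined over some number field. By the Chevalley--Weil theorem \cite[§10.3]{BG}, each $P \in X(L)$ lifts to $Y(L')$, where $L'/L$ has bounded degree and is unramified outside a fixed finite set of rational primes. For given $L$, these fields form a finite computable list by the Hermite--Minkowski theorem, and $\delta(L') \leq \delta(L) + O_Y(1)$ by Lemma \ref{lemma:disc}. The height of $P$ is bounded linearly by that of the image of its lift in $C(L')$. Now apply the preceding theorems to $C$ over $L'$.
\end{proof}

We note two limits of the method.
\begin{enumerate}
  \item The growth condition on $\kappa(d)$ could perhaps be relaxed by a more economical recursion, but the degree must grow at least linearly with the multiplicity. Indeed, suppose an \'etale cover of degree $N$ of a genus $2$ curve carries a function whose fibers over $0, 1, \infty$ are divisible by $M \geq 4$. Then the Riemann--Hurwitz formula gives $2N \geq M - 3$.
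  \item To reach every curve of genus at least $2$ in this way, one would need each of them to have an \'etale cover dominating a hyperelliptic curve. This is a case of an open question of Bogomolov and Tschinkel \cite{BT02}.
\end{enumerate}

\section{Examples}
\label{section:examples}

\begin{example}[A good prime appearing to the fourth power]
The genus $2$ curve
\[
C\colon y^2 = x(x + 23)(x + 27)(x + 96)(x + 104)
\]
has good reduction at $5$ and contains the point $(1/25,\ 1559376/3125)$. Take $(e_1, e_2, e_3, e_4) = (0, -27, -23, -96)$ in Definition \ref{def:u}. We may choose $(s_1, s_2, s_3, s_4) = \frac{1}{5}(1, 26, 24, 49)$, which gives
\[
u = \frac{625}{529}, \qquad 1 - u = -\frac{96}{529}.
\]
The resulting $abc$ triple is $23^2 + 2^5 \cdot 3 = 5^4$. The primes $2$, $3$ and $23$ divide the discriminant of the quintic. The only other prime is $5$, and it occurs to the fourth power, as Proposition \ref{prop:local} predicts.
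\end{example}

\begin{example}[A curve of too high rank for elliptic Chabauty]
For the curve
\[
C\colon y^2 = x^6 + 4x^5 - 4x^4 - 8x^3 + 4x^2 + 4x,
\]
the method of \cite[§6]{Hast} stops at an elliptic curve of rank $5$ over a quintic field. The sextic has a rational root, so its splitting field has degree at most $120$, and the proof of Theorem \ref{thm:tower} gives $[L_m : \QQ] \leq 1920 \cdot 32^m$.

For each $m$, only finitely many fields $L_m$ can occur. By \eqref{eqn:radical}, an explicit inequality $h(u) \leq \kappa\, r_{L}(u) + c$ for these fields bounds the heights in $C(\QQ)$ as soon as $\kappa < 2^{m+2}/3$. No Mordell--Weil group is involved. Table \ref{tab:tradeoff} shows how the exponent is traded against the degree.

\begin{table}[ht]
  \centering
  \caption{Sufficient $abc$ exponents at the first four levels.}
  \begin{tabular}{c|c|c|r}
    $m$ & \textbf{Multiplicity} & \textbf{Exponent below} & \textbf{Degree at most} \\
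    \hline
    0 & 4 & $4/3$ & 1920 \\
    1 & 8 & $8/3$ & 61440 \\
    2 & 16 & $16/3$ & 1966080 \\
    3 & 32 & $32/3$ & 62914560
  \end{tabular}
  \label{tab:tradeoff}
\end{table}
\end{example}

\end{document}
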